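\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\Dsp}{\mathbb{D}}
\newcommand{\ep}{\epsilon}
\newcommand{\w}{\omega}
\newcommand{\Bak}{\mathcal{B}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\begin{document}

\title[2D Euler non-uniqueness with smooth force]{Non-uniqueness of the 2D Euler equation with smooth data and smooth force on rough domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

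\begin{abstract}
We study the forced 2D incompressible Euler equation on a bounded simply connected domain. If the domain has a reentrant corner, we construct an arbitrarily small $C^\infty$ force under which a fluid initially at rest has a continuum of evolutions with bounded vorticity. The same holds on a $C^1$ domain which is smooth away from one point, and which misses the uniqueness criterion of Agrawal and Nahmod only because the derivative of its Riemann map vanishes there. So no smoothness of the data and the force can make up for one rough boundary point. The difficulty is that a smooth force only creates perturbations which are smaller than every power of their length scale. To amplify them, we show that near the rough point a smooth force can iterate a baker's map on a small piece of fluid at very high speed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

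Let $\Omega\subset\R^2$ be a bounded simply connected domain. An ideal incompressible fluid in $\Omega$, with velocity $u$ and pressure $P$, responds to an external force $f$ according to
\begin{equation}\label{eq:Euler}
u_t+(u\cdot\nabla)u=-\nabla P+f,\qquad \nabla\cdot u=0\quad\text{in }\Omega,\qquad u\cdot n=0\quad\text{on }\partial\Omega .
\end{equation}
In terms of the vorticity $\w=\curl u$ and the Dirichlet Laplacian, this reads
\begin{equation}\label{eq:vorticity}
\w_t+u\cdot\nabla\w=\curl f,\qquad u=\nabla^\perp\Delta^{-1}\w .
\end{equation}
When $\Omega$ is smooth, the initial data and the force determine the motion. This was proved for regular solutions by Wolibner \cite{Wo33} and H\"older \cite{Ho33}, and for bounded vorticity by Yudovich \cite{Yu63}. We ask whether the motion is still determined when $\Omega$ is rough but the data and the force are as smooth as one likes.

Existence is insensitive to the boundary. Taylor \cite{Ta00} constructed global weak solutions on convex domains, and G\'erard-Varet and Lacave \cite{GeLa13} did so on all bounded simply connected domains. The uniqueness results, which are stated mostly for $f=0$, are of two kinds.

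Those of the first kind allow all bounded vorticities and restrict the domain. Corners of angle at most $\pi/2$ were treated in \cite{BaDiTe13,LaMiWa14,DiTe15}. Agrawal and Nahmod \cite{AgNa23} then went below the log-Lipschitz regularity of the velocity. They proved uniqueness when a Riemann map $F:\Dsp\to\Omega$ satisfies
\begin{equation}\label{eq:AN}
\begin{gathered}
\inf_{\Dsp}|F'|>0,\qquad \sup_{\Dsp}|F'|<\infty,\\
\sup_{r<1}\|F'(r\,\cdot)\|_{\dot H^{1/2}(\mathbb S^1)}<\infty,\qquad
\sup_{r<1}\big\|\mathcal H\big(|F'(r\,\cdot)|^2\big)\big\|_{L^\infty(\mathbb S^1)}<\infty,
\end{gathered}
\end{equation}
where $\mathcal H$ is the Hilbert transform. This includes $C^{1,\alpha}$ domains with $\alpha>1/2$.

Those of the second kind allow rougher domains and keep the variations of the vorticity away from the singular part of the boundary. See Lacave \cite{La15}, Lacave and Zlato\v s \cite{LaZl19}, Han and Zlato\v s \cite{HaZl21,HaZl22}, and also \cite{AgNa22}. Reentrant corners are the main obstruction here, since particles can reach them in finite time \cite{LaZl19}. Smooth data can also lose regularity at a singular boundary point \cite{KiZl15,Gu26}. As is pointed out in \cite{AgNa23}, this is why smoothness of the data has not made the uniqueness problem any easier.

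In the whole plane, uniqueness fails for unbounded vorticity. Vishik \cite{Vi18} proved this with a singular force. The force was recently removed by Coiculescu \cite{Co26}, Choi \cite{Ch26}, and Hou, Qin, Song and Zhang \cite{HQSZ26}. In all these examples the data or the force lie outside the class of Yudovich's theorem.

In this paper we show that on rough domains uniqueness fails for zero data and a $C^\infty$ force. Our hypothesis concerns a single boundary point. Let $\Hp$ be the upper half plane.

\begin{assumption}\label{ass:main}
The domain $\Omega$ is bounded and simply connected. There are a conformal map $\Psi$ of $\Hp$ onto $\Omega$ and a function $\gamma:(0,1)\to(0,1]$ such that, as $s\to0$,
\begin{enumerate}
\item $\displaystyle \frac1{\gamma(s)}\,\frac{s\zeta\,\Psi''(s\zeta)}{\Psi'(s\zeta)}\to1$ locally uniformly in $\zeta\in\Hp$;
\item $\gamma(s)\log(1/s)\to\infty$.
\end{enumerate}
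\end{assumption}

The first condition says that at conformal scale $s$ the domain resembles a sector of opening $\pi(1+\gamma(s))$. The second allows this opening to tend to $\pi$, but not too fast. The limit $x_*=\lim_{s\to0}\Psi(is)\in\partial\Omega$ exists by Lemma \ref{lem:scale} below.

\begin{thm}\label{thm:main}
Let $\Omega$ satisfy Assumption \ref{ass:main}, and let $T,\ep_0>0$ and $m_0\in\mathbb N$. There is a force $f\in C_c^\infty(\R^2\times\R;\R^2)$ with
\[
\|f\|_{C^{m_0}}\le\ep_0,\qquad \supp f\subset(\Omega\times[0,T])\cup\{(x_*,0)\},
\]
for which \eqref{eq:Euler} has a continuum of Yudovich weak solutions on $[0,\infty)$ with $u(\cdot,0)=0$. Two of these solutions differ at arbitrarily small positive times.
\end{thm}

Yudovich weak solutions are defined in \S\ref{sec:weak}.

\begin{prop}\label{prop:main}
Assumption \ref{ass:main}, and hence the conclusion of Theorem \ref{thm:main}, holds for the following domains.
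\begin{enumerate}
\item Every Jordan domain with a corner of opening in $(\pi,2\pi]$, and in particular every non-convex simple polygon.
\item A $C^1$ Jordan domain whose boundary is real analytic away from one point, and whose Riemann map satisfies all the conditions in \eqref{eq:AN} except the first.
\end{enumerate}
\end{prop}

We know of no earlier example, on any planar domain, in which $C^\infty$ data and a $C^\infty$ force give two solutions with bounded vorticity. The force in Theorem \ref{thm:main} vanishes to infinite order on $\partial\Omega$ and at $t=0$, and at each time it has compact support in $\Omega$. The solutions satisfy the energy equality, and $\|\w(\cdot,t)\|_{L^\infty}=O(t^M)$ as $t\to0$ for every $M$. So neither energy nor smallness selects one of them. By part (2) of Proposition \ref{prop:main}, neither a corner nor a lack of $H^{3/2}$ regularity of the boundary is needed.

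The force plays an essential role in our proof, and we do not obtain non-uniqueness from smooth data with $f=0$. Convex domains and $C^{1,\alpha}$ domains do not satisfy Assumption \ref{ass:main}, and we make no claim about them.

\medskip
\underline{Strategy of the proof:} A smooth force can create a vortex of radius $R$ only with an amplitude that is $O(R^M)$ for every $M$. To matter, the velocity of such a vortex must be amplified by more than any power of $1/R$, within a time that tends to zero with $R$. Moreover the amplifying flow must itself be driven by a smooth force. We proceed in three steps.

First, a force of size $\ep$ in a fixed interior disc drives flows which are irrotational near $x_*$, and whose strain at $\Psi(is)$ is of order $\ep|\Psi'(is)|^{-2}$. As $\Psi'(is)\to0$, such flows are very fast near $x_*$ even when $\ep$ is very small. We show that the Lie brackets of two of them generate all jets of area preserving maps. This lets us apply an \emph{exactly linear} hyperbolic map to a small disc of fluid.

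Second, we iterate this map to stretch a much smaller disc into a needle. A very weak force which varies slowly along the needle can bend it by an amount comparable to its width. Undoing the stretching turns this bend into a shear of order one, with any profile we choose. Six shears make a baker's map.

Third, we build an infinite chain of stages which accumulate at $t=0$. In each stage the force creates a vortex pair and mixes it by $J$ iterations of the baker's map. It then waits, and finally unmixes the pair. During the wait, the weaker pair left by the previous stage displaces the mixed fluid by about $\pm 2^{-J}/4$. Unmixing magnifies this to $\pm1/4$, which decides the orientation of the new pair. Thus each stage copies a sign from the one before it. Since there is no first stage, both signs occur.

Several ingredients have precedents. Passing a discrepancy outward through finitely many scales, and then letting their number tend to infinity, is also the scheme of Choi \cite{Ch26}, whose amplifier is an unstable vortex quadrupole. Cascades in which strong amplification permits a regular force were developed for blow-up by C\'ordoba and Mart\'inez-Zoroa \cite{CoMa23} and by Alp\"oge, Buckmaster and Coiculescu \cite{AlBuCo26}. Steering a fluid by potential flows goes back to Coron \cite{Cor96} and Glass and Horsin \cite{GlHo10}, and generating diffeomorphisms by brackets is a theme of geometric control \cite{AgCa09,AgSa04}. The view of a fluid as a machine that shifts digits is found in \cite{Mo91,Tao16} and, with smooth forces, in \cite{OA26}.

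In \S\ref{sec:notation} we fix notation and introduce the two potential flows. Weak solutions and their approximation are discussed in \S\ref{sec:weak}. The shears are constructed in \S\ref{sec:frame}, and Theorem \ref{thm:main} and Proposition \ref{prop:main} are proved in \S\ref{sec:proof}. The bracket computations are in the appendix \S\ref{sec:appendix}.

\section{Notation and Preliminaries}\label{sec:notation}

We identify $\R^2$ with $\mathbb C$, and write $v^\perp=(-v_2,v_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\curl v=\partial_1v_2-\partial_2v_1$. Points of $\Hp$ are written $\zeta=\xi+i\eta$. The flow of a vector field $X$ is $e^{tX}$. The $C^m$ norm of a function of $(x,t)$ includes time derivatives. A sequence is \emph{rapidly decaying} if it is $O(n^{-M})$ for every $M$. We put $D=\operatorname{diag}(2,1/2)$. A \emph{shear with profile $g$} is one of the maps
\[
(z_1,z_2)\mapsto(z_1,z_2+g(z_1)),\qquad (z_1,z_2)\mapsto(z_1+g(z_2),z_2).
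\]

Let $G$ be the inverse of the Dirichlet Laplacian on $\Omega$, and let $K=\nabla^\perp G$. The Green's function is $\frac1{2\pi}\big(\log|x-y|-\int_{\partial\Omega}\log|x-y'|\,d\nu_y(y')\big)$, where $\nu_y$ is harmonic measure. Hence for $w\in L^\infty(\Omega)$,
\begin{equation}\label{eq:kernel}
\Big|Kw(x)-\int_\Omega K_0(x-y)w(y)\,dy\Big|\le\frac{\|w\|_{L^1}}{2\pi\dist(x,\partial\Omega)},\qquad K_0(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}

From now on $\Omega$ satisfies Assumption \ref{ass:main}. Define
\[
d(s)=s|\Psi'(is)|,\qquad \Psi_s(\zeta)=\frac{\Psi(s\zeta)-\Psi(is)}{d(s)},\qquad \rho_s=|\Psi_s'|^2 .
\]
Then $\Psi_s(i)=0$ and $\rho_s(i)=1$. Koebe's theorem gives $\dist(\Psi(is),\partial\Omega)\ge d(s)/4$. Integrating condition (1) of the assumption, we get
\begin{equation}\label{eq:rho}
\log\rho_s(\zeta)=2\gamma(s)\big(\log|\zeta|+o(1)\big)\qquad\text{in }C^\infty_{\rm loc}(\Hp).
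\end{equation}

\begin{lemma}\label{lem:scale}
For every $M$ and all small $s$ we have $cs^2\le|\Psi'(is)|\le C_M(\log\frac1s)^{-M}$. In particular $\Psi(is)$ converges to a point $x_*\in\partial\Omega$.
\end{lemma}
\begin{proof}
We have $s\frac{d}{ds}\log|\Psi'(is)|=\gamma(s)(1+o(1))$. For small $s$ this lies between $M/\log(1/s)$ and $2$. Now integrate.
\end{proof}

Fix an open disc $B$ whose closure lies in $\Omega$.

\begin{lemma}\label{lem:controls}
There are $e_1,e_2\in C_c^\infty(B;\R^2)$ such that the functions $\psi_k=G\curl e_k$ satisfy, near $\zeta=0$,
\[
\psi_1\circ\Psi=\eta+O(|\zeta|^3),\qquad \psi_2\circ\Psi=\xi\eta+O(|\zeta|^3).
\]
These expansions may be differentiated.
\end{lemma}
\begin{proof}
Let $w\in C_c^\infty(B)$. Expanding the Green's function of $\Hp$ gives, for small $\zeta$,
\[
(Gw)(\Psi(\zeta))=\sum_{k\ge1}\frac{\Imag\zeta^k}{\pi k}\int_B w(y)\,\Imag\big((\Psi^{-1}(y))^{-k}\big)\,dy .
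\]
The functions $1$, $\Imag\zeta^{-1}$, $\Imag\zeta^{-2}$ are linearly independent on every open set. So we can prescribe the first two coefficients and also require $\int w=0$. Such a $w$ is the curl of a field in $C_c^\infty(B;\R^2)$.
\end{proof}

The two flows we shall use are generated by
\begin{equation}\label{eq:V}
V_{k,s}=-d(s)^2s^{-k}\,\nabla^\perp\psi_k,\qquad k=1,2 .
\end{equation}
Their coefficients are small, as $d(s)^2s^{-k}\le|\Psi'(is)|^2$. Nevertheless, in the coordinate $\zeta$ given by $x=\Psi(s\zeta)$ they have size one:
\begin{equation}\label{eq:Vzeta}
V_{k,s}=\rho_s^{-1}(\partial_\eta h_{k,s},-\partial_\xi h_{k,s}),\qquad h_{1,s}=\eta+O(s^2),\qquad h_{2,s}=\xi\eta+O(s)
\end{equation}
in $C^\infty_{\rm loc}(\Hp)$. Here $h_{k,s}(\zeta)=s^{-k}\psi_k(\Psi(s\zeta))$. We say that $V_{k,s}$ has Hamiltonian $h_{k,s}$ for the area form $\rho_s\,d\xi\wedge d\eta$.

\section{Weak Solutions}\label{sec:weak}

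Throughout this section $f\in C_c^\infty(\R^2\times\R;\R^2)$.

\begin{definition}
A \emph{Yudovich weak solution} of \eqref{eq:Euler} with $u(\cdot,0)=0$ is a pair $(u,\w)$ such that $\w\in L^\infty(\Omega\times(0,\infty))$, $u=K\w$, and
\begin{equation}\label{eq:weak}
\int_0^\infty\!\!\int_\Omega\big(\w\,(\varphi_t+u\cdot\nabla\varphi)+\varphi\curl f\big)\,dx\,dt=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega\times[0,\infty)).
\end{equation}
\end{definition}

This is the notion used in \cite{HaZl21,AgNa23}, with a force added. As $\Omega$ is simply connected, it is equivalent to the weak velocity formulation. By \eqref{eq:weak} we have $\w_t=\curl(f-\w u^\perp)\in L^\infty_tH^{-1}_x$. Hence $u$ is Lipschitz in time with values in $L^2(\Omega)$. Pairing with $G\w\in H^1_0(\Omega)$ gives the energy equality $\frac12\frac{d}{dt}\|u\|_{L^2}^2=\int_\Omega f\cdot u$.

To avoid discussing trajectories near $\partial\Omega$, we obtain our solutions as limits of solutions of
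\begin{equation}\label{eq:trunc}
\w_t+u\cdot\nabla\w=\curl f,\qquad u=\nabla^\perp(\chi\,G\w),\qquad \chi\in C_c^\infty(\Omega).
\end{equation}
This velocity is divergence free and has compact support in $\Omega$.

\begin{lemma}\label{lem:trunc}
Let $t_0>0$, and suppose that $\chi=1$ near the support of $f(\cdot,t)$ for all $t\ge t_0$. For each $\w(\cdot,t_0)\in C_c^\infty(\Omega)$, equation \eqref{eq:trunc} has a unique smooth solution on $[t_0,\infty)$, and
\begin{equation}\label{eq:sup}
\|\w(\cdot,t)\|_{L^\infty}\le\|\w(\cdot,t_0)\|_{L^\infty}+\int_{t_0}^t\|\curl f\|_{L^\infty}\,dt'.
\end{equation}
The solution at time $t$ depends continuously, in $L^2$, on the initial datum.
\end{lemma}
\begin{proof}
All supports stay in a fixed compact subset of $\Omega$. There the Green's function is the Newtonian kernel plus a smooth function. So $\w\mapsto u$ obeys the same log-Lipschitz and Schauder estimates as the Biot--Savart law in the plane, and the classical proof of global smooth existence applies, see \cite{MaBe02}. The bound \eqref{eq:sup} follows by integrating along trajectories. Two solutions satisfy $\frac{d}{dt}\|\w-\w'\|_{L^2}\le C_\chi\|\nabla\w\|_{L^\infty}\|\w-\w'\|_{L^2}$, which gives the remaining claims.
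\end{proof}

\begin{lemma}\label{lem:limit}
Let $\w_N$ be solutions as in Lemma \ref{lem:trunc}, with initial times $\tau_N\to0$ and cutoffs $\chi_N$. Suppose that $\|\w_N(\cdot,\tau_N)\|_{L^\infty}\to0$, and that $\chi_N=1$ where $\dist(x,\partial\Omega)\ge1/N$. Then along a subsequence $\w_N(\cdot,t)\rightharpoonup\w(\cdot,t)$ in $L^2$ for every $t>0$, where $\w$ is the vorticity of a Yudovich weak solution with zero initial data.
\end{lemma}
\begin{proof}
Extend $\w_N$ to $[0,\tau_N]$ by its initial value. By \eqref{eq:sup} the $\w_N$ are uniformly bounded. For each $\varphi\in C_c^\infty(\Omega)$, the functions $t\mapsto\int\w_N\varphi$ are uniformly Lipschitz. So a subsequence converges weakly in $L^2$, locally uniformly in $t$. Since $K$ is compact on $L^2$, the fields $K\w_N$ converge strongly. On the support of any test function $\chi_N=1$ for large $N$, so we can pass to the limit to get \eqref{eq:weak}.
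\end{proof}

We shall need explicit smooth solutions. Any $e\in C_c^\infty(\Omega\times\R;\R^2)$ generates a \emph{background flow}
\begin{equation}\label{eq:background}
\bar\w=\curl e,\qquad \bar u=K\bar\w,\qquad \bar f=e_t+\bar\w\,\bar u^\perp .
\end{equation}
It satisfies $\bar\w_t+\bar u\cdot\nabla\bar\w=\curl\bar f$, and it is at rest outside the time support of $e$. We use two types. If $e=\alpha(t)e_k(x)$, then $\bar u=\alpha(t)\nabla^\perp\psi_k$. If $e=\nabla^\perp H$ with $H$ compactly supported, then $\bar u=e$. For both types, and $m\ge0$,
\begin{equation}\label{eq:cost}
\|\bar f\|_{C^m}+\|\nabla\bar\w\|_{L^\infty}\le C_m\big(\|e\|_{C^{m+2}}+\|e\|_{C^{m+2}}^2\big).
\end{equation}

\section{Exact shears from a smooth force}\label{sec:frame}

A \emph{word} at scale $s$ is a composition $e^{t_lV_{k_l,s}}\circ\dots\circ e^{t_1V_{k_1,s}}$. Its \emph{length} is $\sum_i(1+|t_i|)$. A \emph{partial word} is a map obtained by stopping this sequence of flows at an intermediate moment. In the next lemma words are written in the coordinate $z=\Psi_s(\zeta)=(x-\Psi(is))/d(s)$, in which they preserve Lebesgue measure.

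\begin{lemma}\label{lem:jets}
Let $j\ge4$. There is a constant $C_j$ such that the following holds for all small $s$. If $A_s$ is one of the maps $z\mapsto Dz$, $z\mapsto D^{-1}z$, $z\mapsto z+\Psi_s(2i)$, then there is a word $W$ of length at most $C_j/\gamma(s)$ with
\[
W(z)=A_s(z)+O(|z|^{j+1})\qquad\text{as }z\to0 .
\]
On $B(0,1/C_j)$ every partial word of $W$ is defined, is $C_j$-bi-Lipschitz, and has $C^{3j}$ norm at most $C_j$. Its values there are at distance at least $1/C_j$ from $\partial\Psi_s(\Hp)$.
\end{lemma}
\begin{proof}
It is enough to show that every sequence $s\to0$ has a subsequence along which the conclusion holds with some constant. We may therefore assume that $\gamma(s)\to\gamma_0\in[0,1]$, and that $\Psi_s$ converges locally uniformly to a univalent map $\Psi_0$. By \eqref{eq:rho}, $\rho_s\to\rho_0=|\zeta|^{2\gamma_0}$.

\smallskip
\textbf{Step 1.} We find a family $\mathcal F$ of vector fields on $\Hp$, Hamiltonian for $\rho_0\,d\xi\wedge d\eta$, with two properties.
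\begin{itemize}
\item[(a)] At each point, every finite jet of a Hamiltonian field is attained by the Lie algebra generated by $\mathcal F$.
\item[(b)] Let $X\in\mathcal F$. Let $E\subset\Hp$ be compact, and let $I\ni0$ be a compact interval such that $e^{tX}$ is defined on $E$ for $t\in I$. Then there are words $W_s^t$ of length $O(1/\gamma(s))$, continuous in $t\in I$, which converge to $e^{tX}$ on $E$ with all derivatives, uniformly in $t$. Their partial words are bounded in each $C^m(E)$ and map $E$ into a fixed compact subset of $\Hp$.
\end{itemize}
If $\gamma_0>0$, let $\mathcal F$ consist of the fields with Hamiltonians $\eta$ and $\xi\eta$. Then (a) is Lemma \ref{lem:corner}, and (b) follows from \eqref{eq:Vzeta} with $W^t_s=e^{tV_{k,s}}$.

Suppose that $\gamma_0=0$, and write $\gamma=\gamma(s)$. Note that $s=o(\gamma)$. All expansions below hold in $C^\infty_{\rm loc}(\Hp)$. The fields $V_{1,s}$ and $V_{2,s}$ tend to $(1,0)$ and $(\xi,-\eta)$. Along the flow of $V_{2,s}$ we have $\frac{d}{dt}\log\eta=-1+2\gamma\log|\zeta|+o(\gamma)$. Hence for $a\in\R$,
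\[
e^a\,h_{1,s}\circ e^{aV_{2,s}}=h_{1,s}+\gamma k_a+o(\gamma),\qquad k_a=\eta\int_0^a\log(e^{2t}\xi^2+e^{-2t}\eta^2)\,dt .
\]
The flow of this Hamiltonian for time $b$ is $e^{-aV_{2,s}}\circ e^{be^aV_{1,s}}\circ e^{aV_{2,s}}$. By variation of constants,
\[
M_{a,b}:=e^{-bV_{1,s}}\circ e^{-aV_{2,s}}\circ e^{be^aV_{1,s}}\circ e^{aV_{2,s}}=\mathrm{id}+\gamma X_{a,b}+o(\gamma),
\]
locally uniformly in $b$. Here $X_{a,b}$ is the field with Hamiltonian
\begin{equation}\label{eq:Hab}
H_{a,b}(\xi,\eta)=\eta\int_0^b\!\!\int_0^a\log\big(e^{2t}(\xi+r)^2+e^{-2t}\eta^2\big)\,dt\,dr .
\end{equation}
Let $\mathcal F=\{X_{a,b}:a,b\in\R\}$. Then (a) is Lemma \ref{lem:flat}. For (b) and $t\ge0$, write $t/\gamma=l+\vartheta$ with $l$ an integer and $0\le\vartheta<1$, and take $W_s^t=M_{a,\vartheta b}\circ(M_{a,b})^l$. This is continuous in $t$, because $M_{a,0}=\mathrm{id}$. It is an Euler scheme for $X_{a,b}$ with step $\gamma$, so it converges as required. For $t<0$ use the inverses of these loops.

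\smallskip
\textbf{Step 2.} We pass to the coordinate $z$. Let $\mathcal J$ be the manifold of $j$-jets at $0$ of area and orientation preserving maps which send $0$ into $\Psi_0(\Hp)$. It is connected, since a germ $\Theta$ fixing $0$ is joined to its linear part through $\Theta(\tau z)/\tau$. Hamiltonian fields act on $\mathcal J$ by composition, and their $j$-jets give all its tangent vectors. So by (a) the action of $\mathcal F$ is bracket generating.

Let $A_0=\lim A_s$. By Lemma \ref{lem:Chow} there are $X_1,\dots,X_l\in\mathcal F$ and $t^*\in\R^l$ such that the map
\[
\mathcal E_0:t\mapsto\big(\text{$j$-jet at $0$ of }e^{t_lX_l}\circ\dots\circ e^{t_1X_1}\big)
\]
is a submersion at $t^*$, with value the jet of $A_0$. Restrict $\mathcal E_0$ to a small closed ball of dimension $\dim\mathcal J$, centered at $t^*$, on which it is an embedding. Replacing each flow by the word from (b), we get continuous maps $\mathcal E_s$ from this ball to $\mathcal J$ which converge uniformly to $\mathcal E_0$. By invariance of the Brouwer degree, the image of $\mathcal E_s$ contains a fixed neighborhood of the jet of $A_0$ when $s$ is small. So it contains the jet of $A_s$, and this gives $W$.

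The bounds on partial words follow from (b). For the bi-Lipschitz bound, note that an area preserving map with bounded $C^2$ norm is bi-Lipschitz on a ball of fixed size.
\end{proof}

We now fix the scales. For large integers $n$ put
\begin{gather*}
s_n=2^{-\lfloor n^{1/8}\rfloor},\qquad p_n=\Psi(is_n),\qquad d_n=d(s_n),\\
\ell_n=2^{-n^{1/4}},\qquad R_n=2^{-\sqrt n},\qquad k_n=\lfloor\sqrt n-2n^{1/4}\rfloor .
\end{gather*}
Then $s_n/s_{n+1}\in\{1,2\}$ and $R_{n+1}/R_n\to1$. By Lemma \ref{lem:scale} and Assumption \ref{ass:main},
\begin{equation}\label{eq:scales}
\frac1{\gamma(s_n)}\le n^{1/8},\qquad \ell_n\le\min(d_n,d_{n+1})^2,\qquad \frac{\ell_n^2}2\le2^{k_n}R_n\le\ell_n^2 .
\end{equation}
Moreover $|\Psi'(is_n)|$, $\ell_n$ and $R_n\ell_n^{-M}$, for any $M$, are rapidly decaying. Fix $L\ge10$ and define
\[
\Lambda=B(0,4L),\qquad \Gamma_n(z)=p_n+R_nz,\qquad \Sigma_n=B\cup B(p_n,5\ell_n)\cup B(p_{n+1},5\ell_n).
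\]
We call $\Gamma_n$ the $n$-th \emph{frame}. If a background flow has flow map $\Phi_t$ and $\Gamma$ is a map into $\Omega$, we call $\Gamma^t=\Phi_t\circ\Gamma$ the \emph{moving frame} starting from $\Gamma$.

\begin{prop}\label{prop:shear}
Fix $m\in\mathbb N$ and constants $C_1,C_2,\dots$. The following holds for all large $n$. Let $S$ be a shear whose profile satisfies $|g|\le L$ and $|g^{(k)}|\le C_kn^{2k}$ for all $k\ge1$. Then there is a background flow, on a time interval of length $n^{-10}$, with these properties.
\begin{enumerate}
\item The supports of $\bar f$ and $\bar\w$ lie in $\Sigma_n$, and $\|\bar f\|_{C^m}+\|\nabla\bar\w\|_{L^\infty}\le1/n$.
\item The moving frame $\Gamma^t$ starting from $\Gamma_n$ is defined on $\overline\Lambda$ and ends at $\Gamma_n\circ S$.
\item For all $t$ and all $w\in L^\infty(\Omega)$,
\begin{equation}\label{eq:frame}
\int_\Lambda\big|(\nabla\Gamma^t(z))^{-1}Kw(\Gamma^t(z))\big|\,dz\le n^3R_n^{-2}\|w\|_{L^1}.
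\end{equation}
\end{enumerate}
There is also a background flow satisfying (1) and (3) whose moving frame starts from $z\mapsto p_{n+1}+R_nz$ and ends at $\Gamma_n$.
\end{prop}
\begin{proof}
We drop the index $n$. Constants may depend on $m$, $L$ and the $C_k$. On each time interval, $\beta(t)$ denotes a rescaled copy of a fixed smooth function which increases from $0$ to $1$ and is constant near the endpoints. Let $\varphi\in C_c^\infty(B(0,5))$ equal $1$ on $B(0,4)$. By \eqref{eq:cost}, property (1) holds if the $C^{m+2}$ norms of the generators $e$ are rapidly decaying.

\smallskip
\textbf{Step 1: exact linear maps.} Put $m'=m+3$ and $j=2m'$. Let $W$ be the word from Lemma \ref{lem:jets} for $A=D^{\pm1}$. On a ball of fixed radius, the map $\Theta=W^{-1}\circ A$ preserves area, is bounded in $C^{3j}$, and equals $z+O(|z|^{j+1})$. The maps
\[
\Theta_\tau(z)=\Theta(\tau z)/\tau=\int_0^1\nabla\Theta(r\tau z)\,z\,dr,\qquad 0\le\tau\le1,
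\]
preserve area and join the identity to $\Theta$. They form the flow of a field $\nabla^\perp H_\tau$, where $H_\tau$ is bounded in $C^{3j-2}$ jointly in $(\tau,z)$ and vanishes to order $j+2$ at $z=0$. Use the stream function
\[
\beta'(t)\,d^2H_{\beta(t)}\Big(\frac{x-p}d\Big)\,\varphi\Big(\frac{x-p}\ell\Big)
\]
on a time interval of length $n^{-12}$. On $B(p,\ell)$ its flow realizes $\Theta$, read in the coordinate $(x-p)/d$. Since $\ell\le d^2$, its $C^{m'}$ norm is at most $n^Cd^{-j}\ell^{j+2-m'}\le n^C\ell^2$, which is rapidly decaying.

Next perform the factors of $W$, each in time $n^{-12}$. By \eqref{eq:V}, the factor $e^{t_iV_{k,s}}$ is generated by $e=-t_i\beta'(t)d^2s^{-k}e_k$. Its $C^{m+2}$ norm is at most $n^C|\Psi'(is)|^2$, which is also rapidly decaying. The length of $W$ is $O(n^{1/8})$, so the total time is at most $n^{-11}$.

The resulting map on $B(p,\ell)$ is exactly $x\mapsto p+D^{\pm1}(x-p)$. All intermediate maps are $C$-bi-Lipschitz on this ball, with values at distance at least $d/C$ from $\partial\Omega$.

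If $s_n=2s_{n+1}$, the same construction at scale $s_{n+1}$, with the third choice of $A_s$, translates $B(p_{n+1},\ell_n)$ to $B(p_n,\ell_n)$. If $s_n=s_{n+1}$, we leave the fluid at rest. This gives the last background flow in the statement.

\smallskip
\textbf{Step 2: stretch, bend and unstretch.} Let $S(z)=(z_1,z_2+g(z_1))$, and put $\lambda=2^{k_n}$. By \eqref{eq:scales}, the sets $RD^iB(0,5L)$ with $|i|\le k_n$ lie in $B(0,\ell)$. Apply Step 1 with $A=D$ a total of $k_n$ times. The moving frame becomes $z\mapsto p+R(\lambda z_1,z_2/\lambda)$.

Let $P'=g$ and $P(0)=0$. For a time $n^{-11}$, use the stream function
\[
\beta'(t)\,R^2P\Big(\frac{(x-p)_1}{\lambda R}\Big)\,\varphi\Big(\frac{x-p}\ell\Big).
\]
By \eqref{eq:scales} its $C^{m'}$ norm is at most $n^CR^2\ell^{-2m'-1}$, which is rapidly decaying. On the moving frame its velocity is $(0,\beta'(t)R\lambda^{-1}g(z_1))$. So it turns the frame into $z\mapsto p+RD^{k_n}S(z)$.

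Now apply Step 1 with $A=D^{-1}$ a total of $k_n$ times. We arrive at $\Gamma_n\circ S$ after a time at most $(2k_n+1)n^{-11}\le n^{-10}$, and we rest for the remaining time. For a shear in the other direction, exchange the two coordinates and change the sign of the stream function.

\smallskip
\textbf{Step 3: proof of \eqref{eq:frame}.} At every moment $\Gamma^t(z)=\Phi(RD^iS'(z))$, where $|i|\le k_n$ and $S'$ is a shear with profile $\tau g$ for some $0\le\tau\le1$. The map $\Phi$ is $C$-bi-Lipschitz on $B(0,\ell)$, with values at distance at least $d/C$ from $\partial\Omega$. Put $\mu=2^{|i|}$. Then $|(\nabla\Gamma^t)^{-1}|\le Cn^2\mu/R$. Also $S'$ preserves area and maps $\Lambda$ into $B(0,5L)$.

Given $y\in\Omega$, let $z_0$ minimize $|\Phi(RD^iz)-y|$ over $|z|\le5L$. Then $|\Phi(RD^iz)-y|\ge R|D^i(z-z_0)|/C$ for all $|z|\le5L$. Hence
\[
\int_{B(0,5L)}\frac{dz}{|\Phi(RD^iz)-y|}\le\frac C{\mu R}\int_{B(0,10L)}\frac{dz}{(z_1^2+\mu^{-4}z_2^2)^{1/2}}\le\frac{C(1+\log\mu)}{\mu R}.
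\]
By \eqref{eq:kernel}, the left side of \eqref{eq:frame} is therefore at most
\[
\frac{Cn^2\mu}{R}\Big(\frac{1+\log\mu}{\mu R}+\frac1d\Big)\|w\|_{L^1}\le Cn^{5/2}R^{-2}\|w\|_{L^1}.
\]
Here we used $\mu R\le d$ and $\log\mu\le\sqrt n$. For large $n$ this is \eqref{eq:frame}. The same computation applies to the translation, and to a frame at rest.
\end{proof}

\section{Proof of main results}\label{sec:proof}

We first define the force, and then show that each of its stages copies a sign. There are three constants: $L\ge10$, $\ep\in(0,1/4)$, and $q=\ep/12$. The first two are chosen in the proof of Proposition \ref{prop:copy}.

\smallskip
\noindent\textbf{The baker's map.} On $Q=[0,1)^2$ let
\[
\Bak(z_1,z_2)=\Big(\frac{z_1+b}2,\,2z_2-b\Big),\qquad b=\lfloor2z_2\rfloor .
\]
This is a measure preserving bijection of $Q$. If $z'=\Bak^J(z)$, then
\begin{equation}\label{eq:baker}
2^Jz_1'\equiv z_1\pmod 1,\qquad \Bak^J\big(z+(\tfrac12,0)\big)=z'+(2^{-J-1},0)\quad\text{when }z_1<\tfrac12 .
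\end{equation}
Let $Y_n:\R\to[0,1]$ be a smooth step function which equals $0$ on $(-\infty,-n^{-2}]$ and $1$ on $[n^{-2},\infty)$, obtained by rescaling a fixed function. Let $\chi_0\in C_c^\infty((-4,4);[0,1])$ equal $1$ on $[-3,3]$. Define eight shears by the amount they add to one coordinate:
\[
\begin{array}{llll}
S_1:& z_2\mapsto z_2+z_1\chi_0(z_1), & S_2:& z_1\mapsto z_1-\frac12z_2\chi_0(z_2),\\[2pt]
S_3:& z_2\mapsto z_2-2z_1\chi_0(z_1), & S_4:& z_1\mapsto z_1+\frac14z_2\chi_0(z_2),\\[2pt]
S_5:& z_1\mapsto z_1+\frac12Y_n(z_2-1)\chi_0(z_2),\qquad & S_6:& z_2\mapsto z_2-Y_n(z_1-\frac12)\chi_0(z_1),\\[2pt]
S_7:& z_2\mapsto z_2+L\big(2Y_n(z_1-\frac12)-1\big), & S_8:& z_1\mapsto z_1+L .
\end{array}
\]
Proposition \ref{prop:shear} applies to all of them and to their inverses. Near $Q$ we have $S_4S_3S_2S_1=D^{-1}$.

Let $Q_n$ be the set of points of $Q$ at distance at least $4n^{-2}$ from $\partial Q$ and from the lines $z_1=\frac12$ and $z_2=\frac12$. On $Q_n$,
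\[
S_6\cdots S_1=\Bak,\qquad S_1^{-1}\cdots S_6^{-1}=\Bak^{-1}.
\]
In both products, each factor is affine within distance $n^{-2}$ of the point to which it is applied, and its linear part is bounded by an absolute constant. The shears $S_1,\dots,S_6$ fix the discs $B(c_\pm,3)$, where $c_\pm=(L,\pm L)$.

\smallskip
\noindent\textbf{The force.} Fix $\theta_0\in C_c^\infty((0,\frac1{16})\times(0,1))$ with $\theta_0\ge0$ and $\int\theta_0=1$. Put
\[
\theta(z)=\theta_0\big(z-(\tfrac12,0)\big)-\theta_0(z),\qquad a_n=q^nR_n^{-2},\qquad \theta_n=a_n\,\theta\circ\Gamma_n^{-1}.
\]
Thus $\|\theta_n\|_{L^1}=2q^n$. Choose an integer $J=J_n$ and a time $T_n\in[n^{-2},2n^{-2})$ such that
\begin{equation}\label{eq:tuning}
2^{J}\,T_n\,qa_n=\frac{\pi L}2 .
\end{equation}
For large $n$ we have $1\le J\le Cn$ and $2^Ja_n\le Cn^2$. \emph{Stage $n$} consists of the following steps.
\begin{enumerate}
\item[(i)] \emph{Relocate.} Move the frame $z\mapsto p_{n+1}+R_nz$ to $\Gamma_n$.
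\item[(ii)] \emph{Inject.} For a time $n^{-10}$, apply the force $\beta'(t)a_nR_n\,e_0\circ\Gamma_n^{-1}$, where $e_0\in C_c^\infty((0,1)^2;\R^2)$ and $\curl e_0=\theta$. Its curl is $\beta'(t)\theta_n$.
\item[(iii)] \emph{Mix.} Perform the sequence $S_1,\dots,S_6$ a total of $J$ times.
\item[(iv)] \emph{Wait.} Apply no force for a time $T_n$.
\item[(v)] \emph{Unmix.} Perform the sequence $S_6^{-1},\dots,S_1^{-1}$ a total of $J$ times.
\item[(vi)] \emph{Sort.} Perform $S_7$ and then $S_8$.
\end{enumerate}
In (i), (iii), (v) and (vi) we apply the forces $\bar f$ from Proposition \ref{prop:shear}. In (ii) and (iv) the background flow is zero and the moving frame is $\Gamma_n$. The steps other than (iv) take a total time $O(n^{-9})$.

Let $t_n$ be the sum of the durations of all stages with index at least $n$. Then $t_n\downarrow0$. We place stage $n$ on the interval $[t_{n+1},t_n]$, so larger indices come earlier in time.

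For each fixed $m$, the $C^m$ norm of the force in (ii) is rapidly decaying, since $q^n$ is smaller than every power of $R_n$. Hence we can choose $m(n)\to\infty$ so slowly that Proposition \ref{prop:shear} applies at stage $n$ with $m=m(n)$, and so that the force $f_n$ of the whole stage satisfies $\|f_n\|_{C^{m(n)}}\le1/n$. The $f_n$ have disjoint supports in time. Therefore, for any large $n_0$,
\begin{equation}\label{eq:force}
f=\sum_{n\ge n_0}f_n\in C_c^\infty(\R^2\times\R;\R^2),\qquad \supp f\subset(\Omega\times[0,t_{n_0}])\cup\{(x_*,0)\}.
\end{equation}
Let $\mathcal K_n\subset\Omega$ be a compact set containing $\Sigma_n$ and all the sets $\Gamma^t(\overline\Lambda)$ of stage $n$.

\begin{definition}
Let $\sigma\in\{1,-1\}$. A vorticity $\w$ \emph{stores $\sigma$ at level $n$} if
\[
\w\circ\Gamma_n=a_n\big(\sigma(\mu_+-\mu_-)+r\big),
\]
where $\mu_\pm$ vanishes outside $B(c_\pm,2)$ and
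\[
0\le\mu_\pm\le\|\theta_0\|_{L^\infty},\qquad 1-\ep\le\int\mu_\pm\,dz\le1,\qquad \|r\|_{L^1}\le\ep .
\]
\end{definition}

\begin{prop}\label{prop:copy}
The constants $L$ and $\ep$ can be chosen so that the following holds for all large $n$. Let $\w$ be a smooth solution of \eqref{eq:trunc} on $[t_{n+1},t_n]$, with $\chi=1$ near $\mathcal K_n$. If $\w(\cdot,t_{n+1})$ stores $\sigma$ at level $n+1$, then $\w(\cdot,t_n)$ stores $\sigma$ at level $n$.
\end{prop}
\begin{proof}
Below, $o(1)$ refers to $n\to\infty$ with $L$ and $\ep$ fixed, and it is uniform over all such solutions. The constants $C_*$ are absolute, while $C$ may depend on $L$ and $\ep$. A \emph{particle} is a trajectory $X(t)$ of the smooth area preserving flow of $u$. Its \emph{position} is $\Gamma_n^{-1}(X(t))$. The \emph{size} of a set of particles is its area divided by $R_n^2$, and the set is \emph{negligible} if its size is $o(1)$.

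\smallskip
\textbf{Step 1: decomposition of the vorticity.} Put $w=\w-\bar\w$ and $v=Kw$. Then $u=\bar u+v$ near $\mathcal K_n$. Outside step (ii),
\[
w_t+u\cdot\nabla w=-v\cdot\nabla\bar\w .
\]
During step (ii), the function $w-\beta\theta_n$ satisfies the same equation with right side $-\beta v\cdot\nabla\theta_n$. The gradients of $\bar\w$ and $\theta_n$ are supported in $\Sigma_n$ and bounded by $1$. By \eqref{eq:kernel} and \eqref{eq:scales} we have $\int_{\Sigma_n}|v|\le C\|w\|_{L^1}$.

Duhamel's formula now gives $w=w^{\rm old}+w^{\rm new}+w^{\rm err}$. Here $w^{\rm old}$ is $\w(\cdot,t_{n+1})$ transported by $u$. The term $w^{\rm new}$ is zero before step (ii), equals $\beta\theta_n$ during it, and is transported by $u$ after it. The last term has $L^1$ norm at most $C\int_{t_{n+1}}^t\|w\|_{L^1}\,dt'$. As the stage lasts $O(n^{-2})$, we conclude that
\begin{equation}\label{eq:L1}
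\|w^{\rm old}\|_{L^1}\le3q^{n+1},\qquad \|w\|_{L^1}\le3q^n,\qquad \|w^{\rm err}\|_{L^1}\le Cn^{-2}q^n .
\end{equation}

\smallskip
\textbf{Step 2: particles follow the shears.} While a particle lies in $\Gamma^t(\Lambda)$, its coordinate $z(t)=(\Gamma^t)^{-1}(X(t))$ in the moving frame satisfies $\dot z=(\nabla\Gamma^t)^{-1}v(X(t),t)$. Let $\delta$ be the integral of $|\dot z|$ over all such times outside step (iv). Let $\delta'$ be the same integral over step (iv). By area preservation, \eqref{eq:frame} and \eqref{eq:L1}, the integrals over all particles, normalized by $R_n^{-2}$, satisfy
\[
\int\delta\le Cn^{-9}\,n^3a_n\le Cn^{-4}2^{-J},\qquad \int\delta'\le Cn^{-2}\,n^3a_n .
\]
So outside a negligible set of particles,
\begin{equation}\label{eq:drift}
\delta\le n^{-3}2^{-J},\qquad \delta'\le1/n .
\end{equation}
Suppose that such a particle has position $z\in B(0,2L)$ when we begin to perform a shear $S$. Then it stays in $\Gamma^t(\Lambda)$, and it ends at $S(z+\hat z)$, where $|\hat z|$ is at most the contribution of this shear to $\delta$.

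Consider a particle which begins step (iii) at $z\in Q$. The set of $z\in Q$ for which one of $z,\Bak z,\dots,\Bak^Jz$ lies outside $Q_n$ has measure $O(Jn^{-2})=O(1/n)$. We discard this set, together with the particles violating \eqref{eq:drift}. Let $E_i$ be the position after $i$ rounds minus $\Bak^iz$. As long as $|E_i|+\delta$ is smaller than a small absolute multiple of $n^{-2}$, the particle meets only the affine pieces of the shears, and
\[
E_{i+1}=D^{-1}E_i+O(\delta_i),\qquad \textstyle\sum_i\delta_i\le\delta .
\]
By induction $|E_i|\le C2^J\delta\le Cn^{-3}$ for all $i\le J$. The first coordinate is contracted by $D^{-1}$, so that of $E_J$ is $O(\delta)$. By \eqref{eq:baker}, the position $z'$ at the end of step (iii) satisfies
\begin{equation}\label{eq:mix}
z'=\Bak^Jz+o(1),\qquad 2^Jz_1'\equiv z_1+o(1)\pmod1 .
\end{equation}

Let $z''$ be the position at the end of step (iv). By \eqref{eq:drift}, it lies within $2/n$ of $Q$. By area preservation we may discard a further negligible set and assume that $z'',\Bak^{-1}z'',\dots,\Bak^{-J}z''$ all lie in $Q_n$. The same induction, with $D$ in place of $D^{-1}$, shows that the position $z'''$ at the end of step (v) satisfies
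\begin{equation}\label{eq:unmix}
z'''=\Bak^{-J}z''+o(1),\qquad z_1'''\equiv2^Jz_1''+o(1)\pmod1 .
\end{equation}

\smallskip
\textbf{Step 3: the velocity during the wait.} In step (iv) we have $\bar u=0$. Let $Q'=[-1,2]^2$ and $\tilde w=w\circ\Gamma_n$. By \eqref{eq:kernel} and \eqref{eq:L1}, positions in $Q'$ move with velocity
\[
K_0*\tilde w+O(a_nR_n/d_n)=K_0*\tilde w+o(1)\,a_n .
\]
The map $y\mapsto K_0(\cdot-y)$ is bounded and uniformly continuous from $\R^2$ to $L^{3/2}(Q')$. We use this to treat the three parts of $w$. By \eqref{eq:L1}, the contribution of $w^{\rm err}$ is $o(1)a_n$ in $L^{3/2}(Q')$.

Next let $Z_t(z)$ be the position at time $t$ of the particle which begins step (iii) at $z$. The contribution of $w^{\rm new}$ is
\[
a_n\int\theta_0(z)\Big[K_0\big(\cdot-Z_t(z+(\tfrac12,0))\big)-K_0\big(\cdot-Z_t(z)\big)\Big]\,dz .
\]
By \eqref{eq:baker}, \eqref{eq:drift} and \eqref{eq:mix}, the two positions in this formula differ by $o(1)$ outside a set of $z$ of measure $o(1)$. So this contribution is also $o(1)a_n$ in $L^{3/2}(Q')$.

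Finally consider $w^{\rm old}$. The particles which carry $\mu_\pm$ start in $B(c_\pm,2+o(1))$ in the frame $z\mapsto p_{n+1}+R_nz$, because $R_{n+1}/R_n\to1$. The shears $S_1,\dots,S_6$ fix $B(c_\pm,3)$. So by \eqref{eq:drift}, all but a negligible set of these particles have positions in $B(c_\pm,3)$ throughout step (iv). As $\mu_\pm$ is bounded, the negligible set carries mass $o(1)$. Therefore
\[
w^{\rm old}\circ\Gamma_n=qa_n\big(\sigma(\tilde\mu_+-\tilde\mu_-)+\tilde r\big),
\]
where $\tilde\mu_\pm\ge0$ vanishes outside $B(c_\pm,3)$ and has mass in $[1-\ep-o(1),1]$, and $\|\tilde r\|_{L^1}\le\ep+o(1)$. For $z\in Q'$ and $y\in B(c_\pm,3)$, the first component of $K_0(z-y)$ is $\pm\frac1{4\pi L}+O(L^{-2})$, with an absolute constant.

Combining the three parts, we find that in $Q'$ during step (iv),
\begin{equation}\label{eq:signal}
\dot z_1=qa_n\Big(\frac\sigma{2\pi L}+F_1+F_2\Big),\qquad |F_1|\le\frac{C_*}{L^2},\qquad \|F_2(\cdot,t)\|_{L^{3/2}(Q')}\le C_*\ep+o(1).
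\end{equation}

\smallskip
\textbf{Step 4: reading the sign.} Fix $L$ so large that $\frac{\pi L}2\cdot\frac{C_*}{L^2}\le\frac1{32}$. Call a particle \emph{lost} if it stays in $Q'$ during step (iv) and the time average of $|F_2|$ along it exceeds $1/(16\pi L)$. By the inequalities of Jensen and Chebyshev and by area preservation, the lost particles have size at most
\[
(16\pi L)^{3/2}\sup_t\|F_2(\cdot,t)\|_{L^{3/2}(Q')}^{3/2}\le C_*(L\ep)^{3/2}+o(1).
\]

Take a particle which begins step (iii) at $z\in\supp\theta$ and is neither lost nor discarded. By \eqref{eq:tuning} and \eqref{eq:signal}, we have $|2^J(z_1''-z_1')-\sigma/4|\le\frac1{16}$. Together with \eqref{eq:mix} and \eqref{eq:unmix}, this gives
\[
z_1'''\equiv z_1+\frac\sigma4+\kappa\pmod1,\qquad |\kappa|\le\frac1{16}+o(1).
\]
Recall that $\theta$ is positive only where $z_1\in(\frac12,\frac9{16})$, and negative only where $z_1\in(0,\frac1{16})$. Up to $o(1)$, it follows that $z_1'''\in[\frac{11}{16},\frac78]$ if $\sigma\theta(z)>0$, and that $z_1'''\in[\frac3{16},\frac38]$ if $\sigma\theta(z)<0$. Step (vi) then takes the particle into $B(c_+,2)$ in the first case, and into $B(c_-,2)$ in the second.

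Let $\mu_\pm$ now be the density obtained by transporting $(\sigma\theta)_\pm$ along these particles up to time $t_n$. By area preservation $0\le\mu_\pm\le\|\theta_0\|_{L^\infty}$. Also
\[
1\ge\int\mu_\pm\ge1-C_*(L\ep)^{3/2}-o(1).
\]
Since $\bar\w(\cdot,t_n)=0$, the remainder $r$ at level $n$ consists of $w^{\rm old}$, $w^{\rm err}$, and the part of $w^{\rm new}$ carried by lost or discarded particles. By \eqref{eq:L1},
\[
\|r\|_{L^1}\le3q+2C_*(L\ep)^{3/2}+o(1).
\]
Choose $\ep$ so small that $2C_*(L\ep)^{3/2}\le\ep/2$. As $3q=\ep/4$, the vorticity $\w(\cdot,t_n)$ stores $\sigma$ at level $n$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $n_0$ so large that Proposition \ref{prop:copy} holds for $n\ge n_0$, that $t_{n_0}\le T$, and that the force \eqref{eq:force} satisfies $\|f\|_{C^{m_0}}\le\ep_0$. For $N\ge n_0$, choose $\chi_N\in C_c^\infty(\Omega)$ equal to $1$ near $\mathcal K_{n_0}\cup\dots\cup\mathcal K_N$ and on $\{x\in\Omega:\dist(x,\partial\Omega)\ge1/N\}$. For $\sigma\in[-1,1]$, let $\w_N^\sigma$ solve \eqref{eq:trunc} with this cutoff and with
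\[
\w_N^\sigma(\Gamma_{N+1}(z),t_{N+1})=\sigma a_{N+1}\big(\theta_0(z-c_+)-\theta_0(z-c_-)\big).
\]
These data tend to zero in $L^\infty$ as $N\to\infty$. For $\sigma=\pm1$ they store $\sigma$ at level $N+1$. By Proposition \ref{prop:copy}, $\w_N^{\pm1}(\cdot,t_n)$ stores $\pm1$ at level $n$ whenever $n_0\le n\le N$.

Let $\varphi\in C_c^\infty(B(c_+,3);[0,1])$ equal $1$ on $B(c_+,2)$, and define
\[
I_n(\w)=q^{-n}\int_\Omega\w(x,t_n)\,\varphi(\Gamma_n^{-1}(x))\,dx .
\]
Then
\begin{equation}\label{eq:separate}
I_n(\w_N^{1})\ge1-2\ep\ge\tfrac12,\qquad I_n(\w_N^{-1})\le-\tfrac12,\qquad n_0\le n\le N .
\end{equation}
By Lemma \ref{lem:limit}, subsequences of $\w_N^{1}$ and $\w_N^{-1}$ converge to Yudovich weak solutions with force $f$ and zero initial data. The inequalities \eqref{eq:separate} pass to the limit for each $n$. So these two solutions differ at every time $t_n$.

Now let $c\in[-\frac12,\frac12]$. By Lemma \ref{lem:trunc}, the function $\sigma\mapsto I_{n_0}(\w_N^\sigma)$ is continuous. By \eqref{eq:separate} it takes the value $c$ at some $\sigma_N$. A subsequence of $\w_N^{\sigma_N}$ converges to a Yudovich weak solution with $I_{n_0}(\w)=c$. Different values of $c$ give different solutions, which completes the proof. By \eqref{eq:sup}, all these solutions satisfy $\|\w(\cdot,t)\|_{L^\infty}\le\int_0^t\|\curl f\|_{L^\infty}=O(t^M)$ for every $M$.
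\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
(1) Let the corner $x_*$ have opening $\pi\nu$ with $1<\nu\le2$, and choose $\Psi$ with $\Psi(0)=x_*$. Write $\Psi(\zeta)-x_*=\zeta^\nu e^{h(\zeta)}$, with $h$ holomorphic in $\Hp$. Lindel\"of's theorem on corners \cite[Theorem 3.7]{Po92} states that $\Imag h(\zeta)$ has a limit as $\zeta\to0$. Hence $h(s\zeta)-h(is)\to0$ locally uniformly in $\Hp$, that is,
\[
\frac{\Psi(s\zeta)-x_*}{s^\nu e^{h(is)}}\to\zeta^\nu .
\]
Differentiating twice shows that $s\zeta\Psi''(s\zeta)/\Psi'(s\zeta)\to\nu-1$. So Assumption \ref{ass:main} holds with $\gamma=\nu-1$.

\smallskip
(2) For $z\in\Dsp$ put $g(z)=\log\frac{20}{1-z}$, and let $F$ be a primitive of
\[
F'(z)=\exp\big(-c\,(\log g(z))^2\big),
\]
where $c>0$ is small. We have $\Real g>2$ and $|\Imag g|<\pi/2$, so $|\arg g|\le C/|g|$. Hence $\arg F'=-2c\log|g|\arg g$ extends continuously to $\overline\Dsp$, and $|\arg F'|\le\pi/4$ if $c$ is small. Also, for every $M$,
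\begin{equation}\label{eq:example}
|F'(z)|+|1-z|\,|F''(z)|\le C_M\Big(\log\frac{20}{|1-z|}\Big)^{-M}.
\end{equation}
Since $\Real F'>0$ on $\overline\Dsp\setminus\{1\}$, the map $F$ is injective on $\overline\Dsp$. So $\Omega=F(\Dsp)$ is a Jordan domain. Its boundary is real analytic away from $F(1)$. The unit tangent at $F(z)$ is $ize^{i\arg F'(z)}$, which is continuous, so the boundary is $C^1$.

By \eqref{eq:example}, $F'$ is bounded and $F''\in L^2(\Dsp)$. These are the second and third conditions in \eqref{eq:AN}. Next let $|z-z'|=\delta$ be small. If both points are within $2\sqrt\delta$ of $1$, use the bound on $F'$ in \eqref{eq:example}, and otherwise use the bound on $F''$. In both cases $|F'(z)-F'(z')|\le C(\log\frac1\delta)^{-2}$. Thus $|F'|^2$ is Dini continuous on $\overline\Dsp$, which gives the fourth condition. The first fails because $F'(1)=0$.

Finally let $\Psi(\zeta)=F(z)$ with $z=\frac{i-\zeta}{i+\zeta}$. As $\zeta\to0$,
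\[
\frac{\zeta\Psi''(\zeta)}{\Psi'(\zeta)}=2c\,\frac{\log g(z)}{g(z)}\big(1+O(|\zeta|)\big)+O(|\zeta|),\qquad g(z)=\log\frac1{|\zeta|}+O(1).
\]
So Assumption \ref{ass:main} holds with $\gamma(s)=2c\log\log(1/s)/\log(1/s)$ for small $s$.
\end{proof}

\section{Appendix}\label{sec:appendix}

This section contains the three facts used in the proof of Lemma \ref{lem:jets}. The first is a standard form of the Chow--Rashevskii theorem.

\begin{lemma}\label{lem:Chow}
Let $\mathcal F$ be a family of smooth vector fields on a connected manifold, whose Lie algebra spans every tangent space. For any two points $P,P'$ there are $X_1,\dots,X_l\in\mathcal F$ and $t^*\in\R^l$ such that $t\mapsto e^{t_lX_l}\circ\dots\circ e^{t_1X_1}(P)$ is a submersion at $t^*$ and takes the value $P'$ there.
\end{lemma}
\begin{proof}
See \cite{Su76} and \cite[Chapters 5 and 8]{AgSa04}. The proof of Krener's theorem gives such a submersion with some value $P''$. By the Chow--Rashevskii theorem, a fixed composition of flows takes $P''$ to $P'$, and we append it.
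\end{proof}

\begin{lemma}\label{lem:corner}
Let $p>0$. Let $\mathfrak g$ be the Lie algebra generated by $1$, $\eta$ and $\xi\eta$ under the Poisson bracket of $|\zeta|^p\,d\xi\wedge d\eta$. Then at each point of $\Hp$, the functions in $\mathfrak g$ attain every jet of every finite order.
\end{lemma}
\begin{proof}
Put $\tau=\int_0^\xi(r^2+\eta^2)^{p/2}dr$. Then $(\tau,\eta)$ are real analytic coordinates on $\Hp$, in which the area form is $d\tau\wedge d\eta$. The bracket with $\eta$ is $\pm\partial_\tau$. So $\mathfrak g$ contains all the functions $\partial_\tau^kh$, where
\[
h=\xi\eta=\eta^2Z(\tau\eta^{-1-p})
\]
and $Z$ is the inverse of $\xi\mapsto\int_0^\xi(1+r^2)^{p/2}dr$. The function $Z$ is unbounded and sublinear, so it is not a polynomial. Hence the $\partial_\tau^kh$ are nonzero. They are homogeneous in $\zeta$ of different degrees, so $\mathfrak g$ is infinite dimensional.

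We first show that all $2$-jets are attained at a given point. By homogeneity we may take $\eta=1$ there. Suppose that a constant coefficient operator
\[
\mathcal P=c_0+c_1\partial_\eta+c_2\partial_\tau+c_3\partial_\tau\partial_\eta+c_4\partial_\tau^2+c_5\partial_\eta^2
\]
annihilates $\mathfrak g$ at this point. Testing with $1$ and $\eta$ gives $c_0=c_1=0$. Testing with the $\partial_\tau^kh$ and using analyticity gives $\mathcal Ph(\tau,1)=0$ for all $\tau$. As $h$ is odd in $\tau$, the even and odd parts of this identity are
\[
c_2h_\tau+c_3h_{\tau\eta}=0,\qquad c_4h_{\tau\tau}+c_5h_{\eta\eta}=0\qquad\text{on }\eta=1 .
\]
Inverting the power series, we find
\[
h=\tau\eta^{1-p}-\frac p6\,\tau^3\eta^{-1-3p}+\frac{p(7p+6)}{120}\,\tau^5\eta^{-3-5p}+\cdots .
\]
So on $\eta=1$,
\begin{align*}
h_\tau&=1-\tfrac p2\tau^2+\cdots, & h_{\tau\eta}&=(1-p)+\tfrac p2(1+3p)\tau^2+\cdots,\\
h_{\tau\tau}&=-p\tau+\tfrac p6(7p+6)\tau^3+\cdots, & h_{\eta\eta}&=p(p-1)\tau-\tfrac p6(1+3p)(2+3p)\tau^3+\cdots .
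\end{align*}
The determinants of the displayed coefficients in the two rows are $p(p+1)$ and $\frac13p^2(p+1)(p+4)$. Both are nonzero, so $\mathcal P=0$.

Now center the coordinates $(\tau,\eta)$ at the point. Let $P_k$ be the space of homogeneous polynomials of degree $k$. Let $\mathfrak g_k\subset P_k$ consist of the degree $k$ Taylor terms of those elements of $\mathfrak g$ which vanish to order at least $k$. Then $\{\mathfrak g_k,\mathfrak g_l\}\subset\mathfrak g_{k+l-2}$, and we have shown that $\mathfrak g_1=P_1$ and $\mathfrak g_2=P_2$.

Bracketing with $P_1$ shows that $\mathfrak g_k=0$ implies $\mathfrak g_{k+1}=0$. In that case $\mathfrak g$, which consists of analytic functions, would be finite dimensional. So every $\mathfrak g_k$ is nonzero. But $P_k$ is an irreducible module over $P_2\simeq\mathfrak{sl}_2(\R)$. Hence $\mathfrak g_k=P_k$ for all $k$.
\end{proof}

\begin{lemma}\label{lem:flat}
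At each point of $\Hp$, linear combinations of the functions $H_{a,b}$ in \eqref{eq:Hab} attain every jet of every finite order.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be a linear functional on jets of some finite order at $(\xi_0,\eta_0)$ which annihilates every $H_{a,b}$. Apply $\partial_a\partial_b^2$ and put $\mu=e^{-2a}$. We obtain
\[
\mathcal P\Big[\frac\eta{\xi+b+i\mu\eta}\Big]+\mathcal P\Big[\frac\eta{\xi+b-i\mu\eta}\Big]=0\qquad\text{for all }b\in\R,\ \mu>0 .
\]
Both terms are rational functions of $b$ which vanish at infinity. Their only possible poles are $-\xi_0-i\mu\eta_0$ and $-\xi_0+i\mu\eta_0$ respectively, and these are distinct. So each term vanishes identically. Expanding the first at $b=\infty$ gives $\mathcal P[\eta(\xi+i\mu\eta)^k]=0$ for all $k\ge0$ and $\mu>0$. Hence $\mathcal P$ annihilates $\eta$ times every polynomial. Since $\eta_0\ne0$, it follows that $\mathcal P=0$.
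\end{proof}

\end{document}
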